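\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ccyl}{C_{\mathrm{cyl}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\allowdisplaybreaks[2]
\title{A Weil--Petersson Poincar\'e inequality for chordal SLE}
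\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
For every $0<\kappa<4$, we prove that the variance of a functional of
chordal $\mathrm{SLE}_\kappa$ is bounded by a constant times its
Weil--Petersson energy. The energy measures the response to
quasiconformal deformations of the two sides of the curve. It closes to
a Dirichlet form, whose semigroup therefore converges to the SLE law
exponentially fast in $L^2$. The proof uses no convexity or curvature
bound. A change of the target point gives an integration-by-parts
formula whose score is a Brownian increment. We localize this formula,
remove the events on which the curve nearly touches its past, and sum
over all times and scales.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Airault and Malliavin \cite{AM} proposed to study measures on Jordan
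curves through the Weil--Petersson geometry of circle homeomorphisms.
The Loewner energy is a K\"ahler potential for this geometry \cite{Wang},
and SLE satisfies the corresponding integration-by-parts and
quasi-invariance formulas \cite{GQW,BJ,FS}. Cai used the resulting gradient
to define a Dirichlet form for the SLE loop \cite{Response}, constructed
its diffusion \cite{Diffusion}, and characterized that diffusion by a
stochastic equation \cite{Weak}. Convergence to equilibrium is proved in
\cite{Diffusion}, without a rate.

An exponential rate is equivalent to a Poincar\'e inequality. We prove
this inequality for chordal SLE and every $\kappa<4$, with the
Weil--Petersson gradient acting on both sides of the curve.

\subsection{The two-sided response form}

Fix $0<\kappa<4$. Let $\gamma$ be chordal $\mathrm{SLE}_\kappa$ from $0$
to $\infty$ in the upper half-plane $\HH$, driven by $W=\sqrt\kappa B$.
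It is simple, transient, of zero area, and meets $\R$ only at $0$
\cite{RS}. Write $|dz|/\Upsilon(z)$ for the hyperbolic metric on the two
components of $\HH\setminus\gamma$, and $d\lambda=\Upsilon^{-2}dA$ for
hyperbolic area. By Koebe's theorem,
$\Upsilon(z)\asymp\dist(z,\gamma\cup\R)$.

The algebra $\Ccyl$ consists of the real functionals
\[
 F=\phi(I_{\rho_1},\ldots,I_{\rho_j}),\qquad
 I_\rho(\gamma)=\int_\HH\rho(z)\dist(z,\gamma)\,dA(z),
\]
with $\phi\in C_b^1(\R^j)$ and $\rho_i\in C_c(\HH)$. These functionals
determine the curve, so $\Ccyl$ is dense in $L^2(\PP)$. Almost every $z$
has a unique nearest point on $\gamma$. Hence, when the curve moves with
continuous velocity $V$, the derivative of $F$ has the form
\[
 DF(V)=\Rea\int_\gamma V\,d\mathfrak m_F .
\]
The complex measure $\mathfrak m_F$ has total variation and support
bounded uniformly in $\gamma$.

A bounded Beltrami coefficient $\mu$ on $\HH$ generates quasiconformal
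self-maps fixing $0,1,\infty$, with initial velocity
\[
 V_\mu(x)=\int_\HH\bigl[\mu(z)\mathsf K(x,z)
       +\overline{\mu(z)}\mathsf K(x,\bar z)\bigr]dA(z),\qquad
 \mathsf K(x,z)=-\frac{x(x-1)}{\pi z(z-1)(z-x)}.
\]
Thus
\begin{equation}\label{eq:q}
 DF(V_\mu)=\Rea\int_\HH q_F\mu\,dA,\qquad
 q_F(z)=\int\mathsf K(x,z)\,d\mathfrak m_F(x)
     +\overline{\int\mathsf K(x,\bar z)\,d\mathfrak m_F(x)} .
\end{equation}
The response $q_F$ is a holomorphic quadratic differential on
$\HH\setminus\gamma$. Its Weil--Petersson norm and the associated
energy are
\begin{equation}\label{eq:energy}
 \|DF\|_{\mathrm{WP}}^2=\int_{\HH\setminus\gamma}|q_F|^2\Upsilon^2\,dA,
 \qquad \cE(F)=\E\|DF\|_{\mathrm{WP}}^2 .
\end{equation}
Formula \eqref{eq:q} gives $\int|q_F|\,dA\leq C_F$ and
$\Upsilon|q_F|\leq C_F(1+|z|)^{-2}$, so the energy is finite.
If the pullback of $q_F$ from one side of $\gamma$ to the unit disk is
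$\sum_{n\geq2}q_nz^{n-2}$, that side contributes
$\frac\pi2\sum_n|q_n|^2/(n^3-n)$. Up to normalization, this is the norm
used for the interior of the loop in \cite{Response,Diffusion,Weak}.

\subsection{Main results}

\begin{theorem}\label{thm:poincare}
For every $0<\kappa<4$ there is $C_\kappa<\infty$ such that
\begin{equation}\label{eq:poincare}
 \Var(F)\leq C_\kappa\,\cE(F),\qquad F\in\Ccyl .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:gap}
The form $(\cE,\Ccyl)$ is closable, and its closure is a conservative
Dirichlet form on $L^2(\PP)$. Its semigroup $(\mathsf T_t)$ satisfies
\[
 \|\mathsf T_tF-\E F\|_2\leq e^{-t/C_\kappa}\|F-\E F\|_2,
 \qquad F\in L^2(\PP),\quad t\geq0 .
\]
\end{theorem}

Both statements are conformally invariant, and hold in any simply
connected domain with three marked boundary points. The form of
\cite{Response,Diffusion,Weak} concerns a loop and deforms only one of
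its sides; we do not prove a spectral gap for that form. Our argument
does not cover $\kappa=4$ and gives no explicit value of $C_\kappa$.

We follow the martingale approach to Poincar\'e inequalities on path
space \cite{Fang,CHL}. One needs to express stochastic integrals
against $B$ as divergences of deformations with controlled norm.
The effect of a deformation supported away from the curve on the
driving function is computed in \cite{SW}. Here we go in the opposite
direction, and the deformations must reach the curve. We obtain them
from the target-point martingale of Schramm and Wilson \cite{SchW}.

Section~\ref{sec:cutoffs} introduces cutoffs which keep the future of
the curve away from its past. Section~\ref{sec:ward} moves one segment
by a M\"obius map and computes the score and the Beltrami coefficient
of this deformation. Section~\ref{sec:sums} shows that the cutoffs
change the score by an error which remains small after summation over
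all times and scales. Section~\ref{sec:cost} bounds the Weil--Petersson
norm of the sum and proves both theorems.

\section{Loewner estimates and cutoffs}\label{sec:cutoffs}

Positive constants $c,C$ depend only on $\kappa$ and may change from
line to line. Dependence on the small parameter $\eta$ below is shown
by a subscript.

\subsection{Loewner estimates}

Let $(\cF_t)$ be the filtration of $B$ and let $g_t$ be the Loewner
maps. Put
\[
 Z_t=g_t-W_t,\quad y_t=\Ima Z_t,\quad f_t=Z_t^{-1},\quad
 \Upsilon_t=\frac{y_t}{|g_t'|},\quad
 \ell_t=\log\frac{\Upsilon_t}{\Upsilon}\geq0 .
\]
On $\HH\setminus\gamma$ the equation $\partial_tg_t=2/Z_t$ gives
\begin{equation}\label{eq:loewner}
 \partial_ty_t=-\frac{2y_t}{|Z_t|^2},\qquad
 \partial_t\log g_t'=-\frac2{Z_t^2},\qquad
 \partial_t\ell_t=-\frac{4y_t^2}{|Z_t|^4}.
\end{equation}
In particular the sets $A_t=\{1\leq\ell_t\leq3\}$ satisfy
\begin{equation}\label{eq:occupation}
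 \int_0^\infty\one_{A_t}(z)\frac{y_t(z)^2}{|Z_t(z)|^4}\,dt\leq\frac12,
 \qquad z\in\HH\setminus\gamma .
\end{equation}

For $t\geq0$ and $r>0$ let $W_s^{t,r}=r^{-1}(W_{t+r^2s}-W_t)$. If $e$ is
a functional of $W$, then $e^{t,r}$ denotes its value at $W^{t,r}$, and
$e^t=e^{t,1}$. It has the law of $e$ and is independent of $\cF_t$.
For example, $\gamma^t(s)=Z_t(\gamma(t+s))$.

Write $\rad K=\sup_{w\in K}|w|$. We use the deterministic estimates
\begin{equation}\label{eq:deterministic}
 \rad\gamma[0,s]\asymp\sqrt s+\sup_{[0,s]}|W|,\qquad
 |f_s(\zeta)-\widetilde f_s(\zeta)|
 \leq C\Bigl(1+\frac{\sqrt s}{\Ima\zeta}\Bigr)
       \sup_{[0,s]}|W-\widetilde W| .
\end{equation}
For the first see \cite[Chapter 4]{Lawler}. The second is Gronwall's
inequality for the reverse Loewner flow.

\begin{lemma}\label{lem:inputs}
There is $\beta_0\in(0,1)$ such that, for $0<\delta<1$,
\begin{gather}
 \PP\Bigl(\inf_{s\geq1}\Ima\gamma(s)\leq\delta\Bigr)\leq C\delta^c,
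 \label{eq:height}\\
 \PP\bigl(|f_s'(iy)|>y^{-\beta_0}
   \text{ for some }s\leq16,\ y\leq\delta\bigr)\leq C\delta^c .
 \label{eq:tip}
\end{gather}
\end{lemma}
\begin{proof}
Estimate \eqref{eq:tip} follows from \cite[Proposition 4.2]{JL}; see
\cite[Section 4.2]{Tran} for the form uniform in $s$. A multiplicative
constant is absorbed by increasing $\beta_0$.

By time $1$ the curve has left the unit disk. By \cite[Theorem 1.1]{FL},
it returns to $\{|z|\leq2\sqrt\delta\}$ with probability at most
$C\delta^{(8/\kappa-1)/2}$. Any other point of height at most $\delta$
lies in a disk of radius $2\delta$ centered at $j\delta$, with $j\in\Z$
and $|j|\geq c\delta^{-1/2}$. By \cite[Theorem 1.1]{AK}, such a disk is
hit with probability at most $C|j|^{1-8/\kappa}$. Since $\kappa<4$, the
sum is at most $C\delta^{4/\kappa-1}$.
\end{proof}

\subsection{The cutoffs}

Fix $\beta\in(\beta_0,1)$ and $\theta=(1-\beta)/100$. Fix a probability
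density $m\in C_c^\infty(1,2)$ and a smooth nondecreasing function
$\sigma$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty]$.
Put $\vartheta=1-\sigma$. For small $\eta>0$ set
\[
 L=\log(1/\eta),\qquad \eta_k=2^{-\theta k}\eta .
\]

A \emph{slit} $K$ is a simple arc from $0$ into $\HH$. Let
$f_K:\HH\to\HH\setminus K$ be the conformal map sending $0$ to the tip,
with $f_K(\zeta)\sim\zeta$ at infinity. Define
\begin{gather*}
 \Lambda(K)=\sup_{w\in K\setminus\{0\}}\frac{|w|^{1+\theta}}{\Ima w}
       +\frac1{\Ima f_K(0)}+\sup_{0<y\leq1}y^\beta|f_K'(iy)|,\\
 b(K)=\vartheta(L^{-1}\rad K)\,\vartheta(\eta\Lambda(K)).
\end{gather*}

The maps $M_\varepsilon(w)=w/(1-\varepsilon w)$, $\varepsilon\in\R$, form
a group of automorphisms of $\HH$ with generator $w^2$.
If $\rad K\leq4L$ and $0<|\varepsilon|\leq1/(25L)$, put
$X=f_K^{-1}(1/\varepsilon)$. The normalization at infinity gives
\begin{equation}\label{eq:mobius}
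 f_{M_\varepsilon K}=M_\varepsilon\circ f_K\circ N_\varepsilon,\qquad
 N_\varepsilon(\zeta)=\frac{d_\varepsilon\zeta}{1+d_\varepsilon\zeta/X},
 \qquad d_\varepsilon=\varepsilon^2X^2f_K'(X)\asymp1 .
\end{equation}
By Koebe distortion, $\Lambda(M_\varepsilon K)\leq C\Lambda(K)$ in this
range. Choose a smooth probability density $\pi_L$, supported in
$|\varepsilon|\leq1/(100L)$, with $\int|\pi_L'|\leq CL$. Define
\[
 \bar b(K)=\int\pi_L(\varepsilon)b(M_\varepsilon K)\,d\varepsilon,\qquad
 \bar b'(K)=\partial_\varepsilon\bar b(M_\varepsilon K)\big|_{\varepsilon=0}
   =-\int\pi_L'(\varepsilon)b(M_\varepsilon K)\,d\varepsilon .
\]
Write $\bar b_T,\bar b_T'$ for their values at $\gamma[0,T]$.

To control the curve after a time $t$, put $\chi_0(t)=b(\gamma^t[0,16])$.
For $k\geq1$ put
\[
 b_k=\vartheta\Bigl(\eta_k\Bigl[2^{-k}\sup_{s\leq4^{k+2}}|W_s|
     +\sup_{4^k\leq s\leq4^{k+2}}\frac{2^k}{\Ima\gamma(s)}\Bigr]\Bigr),
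 \qquad
 \chi_k(t)=\int m(s)\,b_k^{\,t+4^ks}\,ds .
\]
Finally let $\chi(t)=\prod_{k\geq0}\chi_k(t)$. This is a functional of
$\gamma^t$ with values in $[0,1]$.

\begin{lemma}\label{lem:likely}
For $T\in[1,2]$ and $k\geq1$,
\[
 \PP(\bar b_T\neq1\text{ or }\bar b_T'\neq0)+\PP(\chi_0(0)\neq1)
 \leq C\eta^c,\qquad \PP(b_k\neq1)\leq C\eta_k^c .
\]
\end{lemma}
\begin{proof}
The bound for $b_k$ follows from scaling and \eqref{eq:height}.
For $j\geq0$ and $x\geq1$ put $x_j=(2^{\theta j}x)^{1/3}$. Outside an
event of probability $Cx_j^{-c}$, we have $|\gamma|\leq2^{-j}x_j$ and
$\Ima\gamma\geq2^{-j}/x_j$ on $[4^{-j},4^{2-j}]$. Summing over $j$ bounds
the first term of $\Lambda$ by $x$, outside probability $Cx^{-c}$.
The other terms have polynomial tails by Lemma~\ref{lem:inputs} and
the bound $|f_T'(iy)|\leq C/y$ for $y\leq1$. Thus
\[
 \PP(\Lambda(\gamma[0,T])>x)\leq Cx^{-c},\qquad1\leq T\leq16 .
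\]
The radius has Gaussian tails. If $\rad K\leq L/2$ and
$\Lambda(K)\leq c/\eta$, then $b(M_\varepsilon K)=1$ throughout the
support of $\pi_L$.
\end{proof}

Call $T\in[1,2]$ \emph{admissible} if
$b(M_\varepsilon\gamma[0,T])\chi(T)>0$ for some
$|\varepsilon|\leq1/(50L)$. Write $\br w=\max(|w|,|w|^{-1})$.

\begin{lemma}\label{lem:cone}
If $T$ is admissible, then $\gamma(0,\infty)$, $\gamma^T(0,\infty)$,
$A_0$ and $Z_T(A_T)$ are contained in
\[
 \Gamma=\{w\in\HH:\Ima w\geq c_\eta|w|\br w^{-3\theta}\}.
\]
Moreover, $\Ima\gamma\geq c_\eta$ on $[T,\infty)$, and
\begin{gather}
 |W_s|\leq C_\eta(1+s)^{(1+\theta)/2},\qquad s\geq0,\label{eq:growth}\\
 |f_T'(\zeta)|\leq C_\eta|\zeta|^{-\beta-9\theta},
 \qquad\zeta\in\Gamma,\ |\zeta|\leq1 .\label{eq:cone-tip}
\end{gather}
\end{lemma}
\begin{proof}
The slits $\gamma[0,T]$ and $\gamma^T[0,16]$ have radius at most $3L$
and satisfy $\Lambda\leq C/\eta$. Hence they lie in $\Gamma\cup\{0\}$.
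For each $k\geq1$ we have $b_k^{\,T+s}>0$ for some $s\in[4^k,2\cdot4^k]$.
Imaginary parts decrease under the Loewner flow, so
$\Ima\gamma^T\geq2^{k-1}\eta_k$ on $[3\cdot4^k,17\cdot4^k]$. Also, the
oscillation of $W^T$ on $[2\cdot4^k,17\cdot4^k]$ is at most
$2^{k+2}/\eta_k$. This gives \eqref{eq:growth} and, for $s\geq12$,
\[
 \Ima\gamma(T+s)\geq\Ima\gamma^T(s)\geq c_\eta s^{(1-\theta)/2},\qquad
 |\gamma(T+s)|+|\gamma^T(s)|\leq C_\eta s^{(1+\theta)/2}.
\]
These points therefore lie in $\Gamma$.

Koebe distortion gives
$|f_T'(\zeta)|\leq C(|\zeta|/\Ima\zeta)^3|f_T'(i|\zeta|)|$, which proves
\eqref{eq:cone-tip}. By integration,
$|f_T(\zeta)-\gamma(T)|\leq C_\eta|\zeta|^{1-\beta-9\theta}$ for the same
$\zeta$. Now take $\zeta=\gamma^T(s)$ with $s\leq12$. If $|\zeta|$ is
below a constant depending on $\eta$, then
$\Ima f_T(\zeta)\geq\frac12\Ima\gamma(T)\geq c\eta$. Otherwise
$\Ima f_T(\zeta)\geq\Ima\zeta\geq c_\eta$. This treats the rest of $\gamma$.

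If $\gamma$ misses the hyperbolic ball of radius $1$ about $w$ in $\HH$,
then $\Upsilon(w)\geq\tanh(\frac12)\Ima w$, so $\ell_0(w)<1$. Thus $A_0$
is within hyperbolic distance $1$ of $\gamma$, and lies in $\Gamma$
after decreasing $c_\eta$. The same argument applies to $Z_T(A_T)$ and
$\gamma^T$.
\end{proof}

\section{A M\"obius integration-by-parts formula}\label{sec:ward}

\subsection{The deformation and its score}

For a slit $K$ and a chord $\widetilde\gamma$, write
$K\oplus\widetilde\gamma=K\cup f_K(\widetilde\gamma)$. We deform
$\gamma=\gamma[0,T]\oplus\gamma^T$ into
$(M_\varepsilon\gamma[0,T])\oplus\gamma^T$. Since
$f_T(\zeta)=\zeta+W_T-2T/\zeta+O(\zeta^{-2})$, we have
\[
 d_\varepsilon=1-2\varepsilon W_T+O_\eta(\varepsilon^2)
\]
in \eqref{eq:mobius}. Define, on $\HH\setminus\gamma[0,T]$,
\[
 P(w)=f_T'(\zeta)(\zeta^2+2W_T\zeta),\qquad\zeta=Z_T(w).
\]
The velocity $v_T$ of the deformation is $w^2$ on $\gamma[0,T]$ and
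$w^2-P(w)$ on $\gamma(T,\infty)$. For admissible $T$ and $|w|\geq CL$,
the same expansion gives
\begin{equation}\label{eq:tau}
 w^2-P(w)=\tau_T+O_\eta(|w|^{-1}),\qquad\tau_T=W_T^2-6T .
\end{equation}
By Lemma~\ref{lem:cone}, $v_T$ is then continuous on $\gamma$ and
\begin{equation}\label{eq:speed}
 |v_T(w)|\leq C_\eta\min(1,\Ima w).
\end{equation}

To deform at time $t$ and scale $r$, keep $\gamma[0,t]$ fixed, apply
this deformation to $\gamma^{t,r}$, and map back by $w\mapsto f_t(rw)$.
The velocity is zero on $\gamma[0,t]$, and on the future it equals
\[
 v_{t,r,T}(z)=r\,v_T^{t,r}(Z_t(z)/r)/g_t'(z).
\]
Define the weight $\mathsf g_T=m(T)\bar b_T\chi(T)$ and the score
\begin{equation}\label{eq:score}
 \begin{gathered}
 \Sigma=\int_1^2u_T^*\,\chi(T)\,dT,\qquad h=\frac{6-\kappa}{2\kappa},\\
 u_T^*=-2h\,m(T)W_T\bar b_T-m(T)\bar b_T'
       -\bar b_T\,\partial_T\Bigl(4m(T)\int_0^TW_s\,ds\Bigr).
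 \end{gathered}
\end{equation}

\begin{proposition}\label{prop:ward}
We have $\int\E u_T^*\,dT=0$. For $F\in\Ccyl$, $t\geq0$ and $r>0$,
\begin{equation}\label{eq:ward}
 \E[F\,\Sigma^{t,r}\mid\cF_t]
 =\E\Bigl[\int_1^2\mathsf g_T^{t,r}\,DF(v_{t,r,T})\,dT\Bigm|\cF_t\Bigr].
\end{equation}
\end{proposition}
\begin{proof}
Condition on $\cF_t$ and write $F=G(\gamma^{t,r})$. For the rest of the
proof, $\gamma$ denotes the rescaled future. For a slit $K$ of capacity
time $T(K)$ set
\[
 H(K)=m(T(K))\,\bar b(K)\,
    \widetilde\E\bigl[G(K\oplus\widetilde\gamma)\widetilde\chi(0)\bigr],
\]
where $\widetilde\gamma$ is an independent SLE and $\widetilde\chi$ is
its cutoff. The function $H$ vanishes unless $\rad K\leq3L$ and
$T(K)\in[1,2]$.

The curve $M_\varepsilon\gamma$ is chordal SLE from $0$ to
$x=-1/\varepsilon$. By \cite{SchW}, before it exits the disk of radius
$4L$, its law up to capacity time $T$ has density
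\[
 \Bigl(\frac{x^2g_T'(x)}{Z_T(x)^2}\Bigr)^h
       =1-2h\varepsilon W_T+O_\eta(\varepsilon^2)
\]
with respect to the law of $\gamma[0,T]$. The capacity time
$T_\varepsilon$ of $M_\varepsilon\gamma[0,T]$ satisfies
$\partial_TT_\varepsilon=d_\varepsilon^{-2}
=1+4\varepsilon W_T+O_\eta(\varepsilon^2)$. Integrating over capacity
time gives
\begin{equation}\label{eq:finite-ward}
 \E\int H(M_\varepsilon\gamma[0,T])\,\partial_TT_\varepsilon\,dT
 =\E\int H(\gamma[0,T])(1-2h\varepsilon W_T)\,dT+O_{\eta,F}(\varepsilon^2).
\end{equation}

On the support of the integrands, \eqref{eq:speed} holds along the
whole deformation for small $\varepsilon$. By the Schwarz lemma, the
original curve then moves with speed at most $C_\eta\Ima z$. Hence the
difference quotients of $G$ are uniformly bounded, and we may
differentiate \eqref{eq:finite-ward} at zero. The derivative of
$m(T_\varepsilon)\partial_TT_\varepsilon$ is
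$\partial_T(4m(T)\int_0^TW_s\,ds)$. The product rule and the Markov
property give \eqref{eq:ward}. The same calculation with $G$ and
$\widetilde\chi$ replaced by $1$ proves the first assertion.
\end{proof}

Without cutoffs, the last term of $u_T^*$ integrates to zero and the
score is linear in $W$:
\begin{equation}\label{eq:linear}
 \Sigma_{\mathrm{lin}}=-2h\int m(T)W_T\,dT
       =-c_0\int_0^2\varphi(s)\,dB_s .
\end{equation}
Here $c_0>0$, and $\varphi$ is the probability density on $[0,2]$
proportional to $\int_s^2m$. Neither depends on $\eta$.

\subsection{The Beltrami coefficient}

Put $\omega_t=\sigma(\ell_t)$, extended by $1$ on $\gamma(t,\infty)$.
It equals $1$ near each point of $\gamma(t,\infty)$. It equals $0$ near
each point of $\gamma[0,t]\cup\R$ other than $\gamma(t)$, because the
future curve has positive distance from such a point. The estimate
$|\nabla\log\Upsilon|\leq C/\Upsilon$ for simply connected domains gives
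\begin{equation}\label{eq:omega}
 |\nabla\ell_t|\leq C|g_t'|/y_t\quad\text{on }A_t,\qquad
 |\db\omega_t|\leq C\one_{A_t}|g_t'|/y_t .
\end{equation}

\begin{lemma}\label{lem:beltrami}
If $T$ is admissible for $\gamma^{t,r}$, then
\begin{equation}\label{eq:beltrami}
 DF(v_{t,r,T})=\Rea\int_\HH q_F\Bigl(\mu_{t,r,T}
     +r\,\tau_T^{t,r}\,\sigma(y_t/r)\frac{\db\omega_t}{g_t'}\Bigr)dA,
\end{equation}
where
\begin{equation}\label{eq:local-mu}
 |\mu_{t,r,T}|\leq C_\eta\sum_{s\in\{t,\,t+r^2T\}}
       \one_{A_s}\,\frac{r}{y_s\br{Z_s/r}} .
\end{equation}
\end{lemma}
\begin{proof}
First take $t=0$ and $r=1$. Let $\xi(w)=\vartheta(|w|/(C_1L))$. Choose
$C_1$ so that $\xi=1$ near $\gamma[0,T]$, and so that \eqref{eq:tau} and
$\ell_0-\ell_T\leq1$ hold for $|w|\geq C_1L$. Set
\[
 V=\xi(w^2\omega_0-P\omega_T)+(1-\xi)(w^2-P)\omega_0 .
\]
This field equals $v_T$ on $\gamma$ and vanishes near $\R\setminus\{0\}$.
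It is smooth except at $0$ and $\gamma(T)$. By Lemma~\ref{lem:cone} and
its proof, it is bounded and continuous. Differentiation gives
\[
 \db V=\xi(w^2\db\omega_0-P\db\omega_T)+(1-\xi)(w^2-P)\db\omega_0
       +P(\omega_0-\omega_T)\db\xi .
\]
The last term is supported in a bounded part of $A_0$, away from $0$.
So is $(1-\xi-\sigma(\Ima w))\db\omega_0$, since $A_0\subset\Gamma$.
By \eqref{eq:omega},
$|\xi P\db\omega_T|\leq C_\eta\xi\one_{A_T}|Z_T|/y_T$. Together with
\eqref{eq:tau}, this proves \eqref{eq:local-mu} for
$\mu=\db V-\tau_T\sigma(\Ima w)\db\omega_0$.

The coefficient $\db V$ is bounded away from $\gamma(T)$. Near that
point it is at most $C_\eta|Z_T|^{-3\theta}\one_{A_T}$, and belongs to
$L^3$ by \eqref{eq:cone-tip}. The two singular points are removable, so
$\db V$ is also the distributional derivative.

For general $t,r$, construct $V$ from $\gamma^{t,r}$ and use
$\widehat V=rV(Z_t/r)/g_t'$, extended by zero to $\gamma[0,t]\cup\R$.
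It is bounded and continuous, and $|\db\widehat V(z)|=|\db V(Z_t(z)/r)|$.
After reflection, $\widehat V-V_{\db\widehat V}$ is entire, is
$o(|z|^2)$, and vanishes at $0$ and $1$. Hence it is zero, and
\eqref{eq:q} gives \eqref{eq:beltrami}.
\end{proof}

\section{Sums over times and scales}\label{sec:sums}

For a progressive process $\psi$ write
$\|\psi\|^2=\E\int_0^\infty\psi_t^2\,dt$. For a centered $e\in L^2(\PP)$,
let $\mathsf N(e)$ be the least constant such that
\[
 \Bigl\|\int_0^\infty\psi_t\,r^{-1}e^{t,r}\,dt\Bigr\|_2
       \leq\mathsf N(e)\|\psi\|
\]
for every $\psi$ supported in a bounded time interval. By scaling it
does not depend on $r$. If $e$ is $\cF_S$-measurable, then $\psi_te^t$
and $\psi_se^s$ are orthogonal for $|t-s|>S$. Consequently
\begin{equation}\label{eq:crude}
 \mathsf N(e)\leq\sqrt{2S}\,\|e\|_2 .
\end{equation}

\subsection{A single scale}

Estimate \eqref{eq:crude} loses a factor $2^k$ on the cutoff $\chi_k$.
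The slow variation of $\chi_k$ in time removes this loss.
Call $(u_T)_{1\leq T\leq2}$ a \emph{centered window} if it is
progressive and
\[
 \int\E u_T\,dT=0,\qquad U^2:=\int\E u_T^2\,dT<\infty .
\]
Put
\[
 \Sigma[u]=\int u_T\chi(T)\,dT,\qquad
 \Sigma_k[u]=\int u_T\prod_{j=0}^k\chi_j(T)\,dT\quad(k\geq-1),
\]
and $e_k[u]=\Sigma_k[u]-\Sigma_{k-1}[u]$ for $k\geq0$. The cutoffs at $T$
are independent of $\cF_T$ and their law does not depend on $T$. Thus
all these functionals are centered. Both $\Sigma_k[u]$ and $e_k[u]$ are
measurable at time $20\cdot4^k$.

\begin{lemma}\label{lem:single}
For a centered window, $\mathsf N(e_k[u])\leq CU\eta_k^c$ for $k\geq0$,
and $\mathsf N(\Sigma[u])\leq CU$.
\end{lemma}
\begin{proof}
Omit $[u]$. For $k\leq2$ use \eqref{eq:crude}, independence and
Lemma~\ref{lem:likely}. For $k\geq3$, fix $I=[t_0,t_0+4^{k-2}]$ and put
\[
 \chi_*=\chi_{k-2}\chi_{k-1}(\chi_k-1),\qquad
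 \Delta=4^{-k}\int_{4^k}^{3\cdot4^k}(1-b_k^{\,t_0+s})\,ds .
\]
The variable $\Delta$ is independent of $\cF_{t_0+4^k}$, and
$\|\Delta\|_2\leq C\eta_k^c$. The definition of the cutoffs as time
averages gives
\[
 |\chi_*(t)|+4^k|\chi_*'(t)|\leq C\Delta,\qquad t\in I+[0,2].
\]
It follows that, for $t\in I$,
\[
 |e_k^t-\Sigma_{k-3}^t\chi_*(t)|\leq C4^{-k}\Delta\int|u_T^t|\,dT .
\]
Put $J(s)=\int_{t_0}^s\psi_t\Sigma_{k-3}^t\,dt$. Integration by parts in
time yields
\[
 \Bigl|\int_I\psi_te_k^t\,dt\Bigr|
 \leq C\Delta\Bigl(|J(\sup I)|+4^{-k}\int_I|J(s)|\,ds
       +4^{-k}\int_I|\psi_t|\int|u_T^t|\,dT\,dt\Bigr).
\]
Since $4^{k-2}+20\cdot4^{k-3}\leq4^k$, the expression in parentheses is
independent of $\Delta$. Hence
\[
 \Bigl\|\int_I\psi_te_k^t\,dt\Bigr\|_2
 \leq C\eta_k^c\bigl(\mathsf N(\Sigma_{k-3})+U\bigr)\|\psi\one_I\| .
\]
Partition time into such intervals. Integrals over intervals at
distance greater than $20\cdot4^k$ are orthogonal, so
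\[
 \mathsf N(e_k)\leq C\eta_k^c\bigl(\mathsf N(\Sigma_{k-3})+U\bigr).
\]
As $\sum_k\eta_k^c\leq C$, the discrete Gronwall inequality gives
$\sup_k\mathsf N(\Sigma_k)\leq CU$. Both claims follow, because
$\Sigma_k\to\Sigma[u]$ in $L^2$.
\end{proof}

We apply this to the window $u^*$ of \eqref{eq:score}. From now on put
\[
 e_k=e_k[u^*]\quad(k\geq0),\qquad
 e_{-1}=\Sigma_{-1}[u^*]-\Sigma_{\mathrm{lin}} .
\]
Lemma~\ref{lem:likely}, the bound $|\bar b_T'|\leq C\log(1/\eta)$ and
H\"older's inequality give $U\leq C$ and $\|e_{-1}\|_2\leq C\eta^c$. Thus
\begin{equation}\label{eq:errors}
 \Sigma-\Sigma_{\mathrm{lin}}=\sum_{k\geq-1}e_k,\qquad
 \|e_k\|_2+\mathsf N(e_k)\leq C\eta_k^c .
\end{equation}

\begin{lemma}\label{lem:lipschitz}
Let $k\geq-1$ and $\mathsf M_k=2^{k+1}/\eta$. For every $0<\delta<1$ there
is a functional $\Phi$ of $W|_{[0,20\cdot4^k]}$ with
$\|e_k-\Phi\|_2\leq\delta$, whose Lipschitz constant for the uniform
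norm is at most $(\mathsf M_k/\delta)^C$.
\end{lemma}
The proof is in Appendix~\ref{app:lipschitz}.

\subsection{An adapted reproducing formula}

For $n\in\Z$ put $r_n=2^{-n}$, $\varphi_n(s)=4^n\varphi(4^ns)$ and
$\Pi_n=\varphi_n*\varphi_{n+1}$. Fix a progressive process $p$ with
$\|p\|<\infty$, supported in a bounded interval of $[0,\infty)$. Define
\[
 \psi_n=(\varphi_{n+1}-\varphi_{n-1})*(2\delta_0-\Pi_n-\Pi_{n-1})*p,\qquad
 \Psi_n(t)=4^n\int_0^t\psi_n(s)\,ds .
\]
All kernels are supported in $[0,\infty)$, so these processes are
adapted. The Fourier multiplier defining $\psi_0$ is
$O(\min(x^2,|x|^{-1}))$ at frequency $x$. Plancherel's theorem gives
\begin{equation}\label{eq:square}
 \sum_n\alpha_n^2\leq C\|p\|^2,\qquad
 \alpha_n^2=\|\psi_n\|^2+\|\Psi_n\|^2 .
\end{equation}
Moreover,
$\varphi_n*\psi_n=[(\delta_0-\Pi_{n-1})^{*2}-(\delta_0-\Pi_n)^{*2}]*p$.
The sum over $n$ telescopes to $p$. For a centered functional $e$ and
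$n_0\geq1$, write
\[
 \mathcal S(e)=\sum_{|n|\leq n_0}\int_0^\infty
       \psi_n(t)\,r_n^{-1}e^{t,r_n}\,dt .
\]
By \eqref{eq:linear} and stochastic Fubini,
\begin{equation}\label{eq:reproduce}
 \mathcal S(\Sigma_{\mathrm{lin}})
 =-c_0\sum_{|n|\leq n_0}\int(\varphi_n*\psi_n)\,dB
 \longrightarrow-c_0\int p\,dB\quad\text{in }L^2\text{ as }n_0\to\infty .
\end{equation}

\subsection{The total cutoff error}

\begin{proposition}\label{prop:error}
Uniformly in $n_0$,
$\|\mathcal S(\Sigma-\Sigma_{\mathrm{lin}})\|_2\leq C\eta^c\|p\|$.
\end{proposition}
\begin{proof}
For $j\in\Z$ and a progressive process $Y$, define $\mathsf P_jY$ on each
cell $I$ of the grid $4^{-j}\Z$ by
\[
 \mathsf P_jY=\E\Bigl[\frac1{|I|}\int_IY_s\,ds\Bigm|\cF_{\inf I}\Bigr].
\]
These are increasing orthogonal projections. They tend strongly to the
identity as $j\to\infty$ and to zero as $j\to-\infty$.

Fix $k\geq-1$ and write $S=20\cdot4^k$, $\mathsf M=\mathsf M_k$ and
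$e_k=\int_0^S\mathsf k_s\,dB_s$. Let $Y_n$ be the It\^o integrand of the
$n$th term of $\mathcal S(e_k)$. We claim that, for $j\geq0$,
\begin{equation}\label{eq:localized}
 \|(1-\mathsf P_{n+j})Y_n\|+\|\mathsf P_{n-j}Y_n\|
       \leq C\mathsf M^C2^{-cj}\alpha_n .
\end{equation}
By scaling take $n=0$, so that
$Y_0(s)=\int\psi_0(t)\mathsf k_{s-t}^t\,dt$.

For the first term, take any translate of the grid $4^{-j}\Z$. Let the
coarse partition consist of $0$ and every $2^j$th positive grid point.
Take $\Phi$ from Lemma~\ref{lem:lipschitz}, with Lipschitz constant
$\mathsf L$, and evaluate it on the piecewise linear interpolation of
$W$ along the coarse partition. This changes $\Phi$ by at most
$C\mathsf L\sqrt S\,2^{-j/4}$ in $L^2$. The new functional is a Lipschitz
function of the coarse increments. Its It\^o integrand is bounded by
$C\mathsf L$ and is a martingale on each coarse cell.

Freeze this integrand at the left endpoint of every fine cell, and set
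it to zero on the cell containing $0$. By orthogonality of martingale
increments, the squared error is at most $C\mathsf L^24^{-j}$ per coarse
cell. There are at most $CS2^j$ coarse cells. Choosing
$\delta=2^{-cj}$ with $c$ small, we obtain a simple adapted process
$\widetilde{\mathsf k}$ on the fine grid, supported in $[0,S+2]$, with
\[
 \|\mathsf k-\widetilde{\mathsf k}\|\leq C\mathsf M^C2^{-cj}.
\]
For each $t$ use the grid translated by $-t$. Then
$s\mapsto\psi_0(t)\widetilde{\mathsf k}_{s-t}^t$ lies in the range of
$\mathsf P_j$. Cauchy--Schwarz in $t$ and independence prove the first
bound in \eqref{eq:localized}.

For the second term we may assume $4^j>2S$. Let $I=[t_0,t_1]$ be a cell
of length $4^j$. For $t\in[t_0,t_1-S]$,
\[
 \E\Bigl[\int_I\mathsf k_{s-t}^t\,ds\Bigm|\cF_t\Bigr]
       =\E\int_0^S\mathsf k_s\,ds=:\bar{\mathsf k},\qquad
 |\bar{\mathsf k}|\leq C\sqrt S .
\]
These values of $t$ contribute
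$\bar{\mathsf k}\,\E[\Psi_0(t_1-S)-\Psi_0(t_0)\mid\cF_{t_0}]$ to
$\E[\int_IY_0\mid\cF_{t_0}]$. The other contributing values lie in
$I'=[t_0-S,t_0]\cup[t_1-S,t_1]$, and give a term of $L^2$ norm at most
$CS\|\psi_0\one_{I'}\|$. For any unit interval $I''$ containing $t$,
\begin{equation}\label{eq:trace}
 \|\Psi_0(t)\|_2\leq\|\Psi_0\one_{I''}\|+\|\psi_0\one_{I''}\| .
\end{equation}
Summing the squares over cells gives
$\|\mathsf P_{-j}Y_0\|^2\leq CS^24^{-j}\alpha_0^2$. This proves
\eqref{eq:localized}.

We also have $\|Y_n\|\leq C\eta_k^c\alpha_n$ by \eqref{eq:errors}. For fixed
$j\in\Z$, the projections $\mathsf P_{n+j+1}-\mathsf P_{n+j}$ are mutually
orthogonal as $n$ varies. The It\^o isometry and \eqref{eq:square} now
give
\[
 \|\mathcal S(e_k)\|_2
 \leq C\|p\|\sum_{j\in\Z}\min\bigl(\eta_k^c,\mathsf M_k^C2^{-c|j|}\bigr)
 \leq C\eta_k^c(\log\mathsf M_k)\|p\| .
\]
Summation over $k$ completes the proof.
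\end{proof}

\section{The Weil--Petersson cost and the spectral gap}\label{sec:cost}

\begin{proposition}\label{prop:cost}
Uniformly in $n_0$, every $F\in\Ccyl$ satisfies
\[
 |\E[F\mathcal S(\Sigma)]|\leq C_\eta\,\cE(F)^{1/2}\|p\| .
\]
\end{proposition}

Put $Q=|q_F|\Upsilon^2$, so that $|q_F|\,dA=Q\,d\lambda$ and
$\|DF\|_{\mathrm{WP}}^2=\int Q^2\,d\lambda$. By Proposition~\ref{prop:ward}
and Lemma~\ref{lem:beltrami},
\begin{equation}\label{eq:split}
 \E[F\mathcal S(\Sigma)]
   =\E\Rea\int q_F(\mu_{\mathrm{loc}}+\mu_{\mathrm{tr}})\,dA,
\end{equation}
where, with sums over $|n|\leq n_0$,
\begin{align*}
 \mu_{\mathrm{loc}}&=\sum_n\int\psi_n(t)\,r_n^{-1}
       \int\mathsf g_T^{t,r_n}\mu_{t,r_n,T}\,dT\,dt,\\
 \mu_{\mathrm{tr}}&=\sum_n\int x_n(t)\,\sigma(y_t/r_n)
       \frac{\db\omega_t}{g_t'}\,dt,\qquad
 x_n(t)=\psi_n(t)\Bigl(\int\mathsf g_T\tau_T\,dT\Bigr)^{t,r_n}.
\end{align*}
Fubini's theorem applies to the second term by \eqref{eq:omega} and
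$\int|q_F|\,dA\leq C_F$. For the first it is justified by the next
estimate. We prove the proposition by bounding the two terms separately.

\subsection{The local part}

Let $s$ be one of the two times in \eqref{eq:local-mu}, and put
$w=Z_s/r$. On $A_s$ we have $w\in\Gamma$ and
$d\lambda\leq C(\Ima w)^{-2}dA(w)$. Cauchy--Schwarz gives
\[
 \Bigl(\int_{A_s}\frac{Q\,d\lambda}{y_s\br w}\Bigr)^2
 \leq C\int_{A_s}Q^2\frac{y_s^2}{|Z_s|^4}\br w^{-1/2}\,d\lambda\;
       \int_\Gamma\br w^{-3/2}\Bigl(\frac{|w|}{\Ima w}\Bigr)^6
       \frac{dA(w)}{|w|^2}.
\]
The last integral is finite because $18\theta<3/2$. Denote the first
integral on the right by $\mathcal Q_r(s)$. Since
$\sum_n\br{Z/r_n}^{-1/2}\leq C$ for every $Z\neq0$, the occupation bound
\eqref{eq:occupation} gives
\[
 \sum_n\int_0^\infty\mathcal Q_{r_n}(s)\,ds\leq C\|DF\|_{\mathrm{WP}}^2 .
\]
Apply Cauchy--Schwarz in $n$, $t$ and the probability variable, and use
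$\mathsf g_T\leq m(T)$ and \eqref{eq:square}. We obtain
\begin{equation}\label{eq:cost-local}
 \E\int Q\,|\mu_{\mathrm{loc}}|\,d\lambda\leq C_\eta\,\cE(F)^{1/2}\|p\| .
\end{equation}

\subsection{The translation part}

The translation $\tau_T$ in \eqref{eq:tau} is felt at all scales larger
than $r_n$. We first show that its time integral has cancellation. If
$J\subset I$ are deterministic intervals and $|I|\geq r_n^2$, then
\begin{equation}\label{eq:cancel}
 \Bigl\|\int_Jx_n(t)\,dt\Bigr\|_2
 \leq Cr_n\bigl(\|\psi_n\one_I\|+\|\Psi_n\one_I\|\bigr).
\end{equation}
By scaling take $n=0$. Put $\bar\tau=\int m(T)\E[\bar b_T\tau_T]\,dT$.
Both $u_T=m(T)(\bar b_T\tau_T-\bar\tau)$ and $m'(T)$ are centered windows
of bounded norm. The process $\widetilde\chi(t)=\int m(T)\chi(t+T)\,dT$
takes values in $[0,1]$ and has derivative $-\Sigma[m']^t$. Therefore
\[
 x_0(t)=\psi_0(t)\Sigma[u]^t+\bar\tau\,\Psi_0(t)\Sigma[m']^t
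       +\bar\tau\,(\Psi_0\widetilde\chi)'(t).
\]
Lemma~\ref{lem:single} and \eqref{eq:trace} prove \eqref{eq:cancel}.

Write $\sigma(y)=\sum_{k\geq0}\sigma_1(2^{-k}y)$, where
$\sigma_1(y)=\sigma(y)-\sigma(y/2)$ is supported in $[1,4]$. Fix $k\geq0$.
For each $n$ put $R=2^kr_n$ and partition time into intervals $I$ of
length $R^2$. Define
\[
 \mu_{n,I}=\int_Ix_n(t)\,G_t\,dt,\qquad
 G_t=\sigma_1(y_t/R)\,\frac{\sigma'(\ell_t)\db\ell_t}{g_t'} .
\]
Then $\mu_{\mathrm{tr}}$ is the sum of these terms over $k,n,I$.
Equation \eqref{eq:loewner} gives
$|\partial_t\db\ell_t|\leq C|g_t'|/y_t^3$. With \eqref{eq:omega}, it follows
that $|G_t|\leq C/R$ and $|\partial_tG_t|\leq C/R^3$. Integration by parts
yields
\begin{equation}\label{eq:block}
 |\mu_{n,I}|\leq\frac CRX_{n,I}\one_{E_{n,I}},\qquad
 X_{n,I}=\Bigl|\int_Ix_n\Bigr|
     +R^{-2}\int_I\Bigl|\int_{\inf I}^sx_n\Bigr|\,ds .
\end{equation}
Here $E_{n,I}$ is the set of $z$ for which some $t\in I$ satisfies
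\begin{equation}\label{eq:active}
 x_n(t)\neq0,\qquad z\in A_t,\qquad R\leq y_t(z)\leq4R .
\end{equation}
We claim the pathwise bounds
\begin{equation}\label{eq:overlap}
 \sum_{n,I}\one_{E_{n,I}}\leq C_\eta2^{16\theta k},\qquad
 \lambda(E_{n,I})\leq C_\eta2^{4\theta k}.
\end{equation}

If \eqref{eq:active} holds, then $\gamma^{t,r_n}$ has an admissible
time. Lemma~\ref{lem:cone} gives
\begin{equation}\label{eq:position}
 |Z_t(z)|+\sup_{0\leq s\leq R^2}|W_{t+s}-W_t|\leq C_\eta R\,2^{4\theta k}.
\end{equation}
Since $|\partial_sy_s^2|\leq4$, we have $y_s(z)\asymp R$ and
$|Z_s(z)|\leq C_\eta R2^{4\theta k}$ on $[t,t+R^2/8]$. By
\eqref{eq:loewner}, $\ell_s(z)$ decreases by at least
$c_\eta2^{-16\theta k}$ on that interval. For fixed $z$, choose one such
interval for each pair $(n,I)$ with $z\in E_{n,I}$. They have bounded
overlap, because $y_s(z)$ determines $n$ up to a bounded ambiguity. On
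all of them $0\leq\ell_s(z)\leq3$. This proves the first bound in
\eqref{eq:overlap}.

For the second, let $t_0=\inf\{t\in I:x_n(t)\neq0\}$. The bound on $W$ in
\eqref{eq:position} holds at $t_0$ by continuity. Running
\eqref{eq:loewner} backward from $t$ to $t_0$ shows that every
$z\in E_{n,I}$ satisfies
\[
 R\leq y_{t_0}(z)\leq5R,\qquad
 |Z_{t_0}(z)|\leq C_\eta R\,2^{4\theta k},\qquad\ell_{t_0}(z)\leq7 .
\]
In the coordinate $Z_{t_0}$, this set has area at most
$C_\eta R^22^{4\theta k}$, and $\lambda$ has density at most $CR^{-2}$ on
it. This proves \eqref{eq:overlap}.

Combining \eqref{eq:block}, \eqref{eq:overlap}, \eqref{eq:cancel} and
\eqref{eq:square}, we find
\[
 \E\int\Bigl|\sum_{n,I}\mu_{n,I}\Bigr|^2d\lambda
 \leq C_\eta2^{20\theta k}\sum_{n,I}\frac{\E X_{n,I}^2}{4^kr_n^2}
 \leq C_\eta2^{(20\theta-2)k}\|p\|^2 .
\]
The square roots are summable over $k$. Hence
$\E\int|\mu_{\mathrm{tr}}|^2d\lambda\leq C_\eta\|p\|^2$. Together with
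\eqref{eq:split} and \eqref{eq:cost-local}, this proves
Proposition~\ref{prop:cost}.\qed

\subsection{Final proof of Theorems~\ref{thm:poincare} and~\ref{thm:gap}}

Let $F\in\Ccyl$ and write $F=\E F+\int a\,dB$, so that
$\|a\|^2=\Var(F)$. The variable
$\mathcal S(\Sigma-\Sigma_{\mathrm{lin}})$ is centered.
Propositions~\ref{prop:error} and~\ref{prop:cost} give
\[
 |\E[F\mathcal S(\Sigma_{\mathrm{lin}})]|
 \leq\bigl(C_\eta\,\cE(F)^{1/2}+C\eta^c\|a\|\bigr)\|p\| .
\]
Let $n_0\to\infty$ and use \eqref{eq:reproduce}. Taking the supremum over
$p$ with $\|p\|\leq1$ yields
\[
 c_0\|a\|\leq C_\eta\,\cE(F)^{1/2}+C\eta^c\|a\| .
\]
Choose $\eta$, depending only on $\kappa$, with $C\eta^c\leq c_0/2$. This
proves Theorem~\ref{thm:poincare}.

Closability is proved in Appendix~\ref{app:closable}. The chain rule
$q_{\phi(F)}=\phi'(F)q_F$ makes the closure Markovian, and $\cE(1)=0$
makes it conservative. Inequality \eqref{eq:poincare} passes to the
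closure. The spectral theorem then gives Theorem~\ref{thm:gap}.\qed

\appendix
\section{Regularity of the cutoffs and closability}

\subsection{Proof of Lemma~\ref{lem:lipschitz}}\label{app:lipschitz}

For $0<\delta\leq\eta$, let $\mathcal G$ be the set of driving functions
on $[0,16]$ which generate a slit and satisfy
\begin{gather*}
 |f_s'(iy)|\leq y^{-\beta_0}\quad(s\leq16,\ y\leq\delta),\qquad
 \rad\gamma[0,16]\leq\delta^{-1},\\
 \frac{|\gamma(s)|^{1+\theta}}{\Ima\gamma(s)}\leq\delta^{\theta/4}
       \quad(0<s\leq\delta),\qquad
 \Ima\gamma(s)\geq\delta\quad(\delta\leq s\leq16).
\end{gather*}
Lemma~\ref{lem:inputs} and the dyadic argument in Lemma~\ref{lem:likely}
give $\PP(W\notin\mathcal G)\leq C\delta^c$. For
$W,\widetilde W\in\mathcal G$ and $y\leq\delta$, comparison with $f_s(iy)$
and \eqref{eq:deterministic} give
\[
 \sup_{s\leq16}|\gamma(s)-\widetilde\gamma(s)|
       \leq Cy^{1-\beta_0}+Cy^{-1}\|W-\widetilde W\|_\infty .
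\]
Take $y$ to be a large fixed power of $\delta$.

In $\Lambda$, the times $s\leq\delta$ and the heights at most $\delta$
contribute at most $\delta^{\theta/4}+\delta^{\beta-\beta_0}$. The other
times are controlled by the last display and $\Ima\gamma\geq\delta$. The
other heights are controlled by \eqref{eq:deterministic} and Cauchy's
estimate. The same bounds hold for $\Lambda(M_\varepsilon\gamma[0,T])$
when $\rad\gamma[0,T]\leq4L$ and $|\varepsilon|\leq1/(100L)$. Indeed, use
\eqref{eq:mobius}: the coefficients of $N_\varepsilon$ are determined by
$f_T$ outside a disk of radius comparable to $L$, and are Lipschitz in
$W$ with a constant polynomial in $L$. For $\rad\gamma[0,T]>3L$ the
cutoff $b(M_\varepsilon\gamma[0,T])$ vanishes.

Thus each cutoff $\mathsf b=b(M_\varepsilon\gamma[0,T])$, $1\leq T\leq16$,
satisfies
\[
 |\mathsf b(W)-\mathsf b(\widetilde W)|
       \leq C\delta^c+\delta^{-C}\|W-\widetilde W\|_\infty
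       \qquad\text{on }\mathcal G .
\]
So does each $b_j$ after Brownian scaling. The functional
\[
 W\longmapsto1\wedge\inf_{\widetilde W\in\mathcal G}
    \bigl(\mathsf b(\widetilde W)+\delta^{-C}\|W-\widetilde W\|_\infty\bigr)
\]
is $\delta^{-C}$-Lipschitz and is within $C\delta^c$ of $\mathsf b$ in $L^2$.

In $u_T^*$, the factors $W_T$ and $\int_0^TW_s\,ds$ can be truncated at
$CL$ without changing its value. Hence $\Sigma_k[u^*]$ is an integral of
products of at most $k+2$ shifted cutoffs and one bounded Lipschitz
factor. The integrating measure has total variation at most $CL$.
Replacing each cutoff by its approximation gives an $L^2$ error at most
$C(k+2)L^2\delta^c$ and a Lipschitz constant at most
$C(k+2)L^2\delta^{-C}$. The functional $\Sigma_{\mathrm{lin}}$ is already
Lipschitz. Replacing $\delta$ by a large power of $\delta/\mathsf M_k$
proves the lemma.\qed

\subsection{Closability}\label{app:closable}

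Fix $z_0\in\HH$, $0<\varrho<\Ima z_0/100$, and a smooth $\mu$ supported in
the disk of radius $\varrho$ about $z_0$. Constants may now depend on
these data. Let $\Phi_\varepsilon$ be the normalized quasiconformal
self-map of $\HH$ with coefficient $\varepsilon\mu$, and let $\varsigma$ be
the first time at which $|\gamma(t)-z_0|=50\varrho$.

For $t<\varsigma$ put $H_t=\widetilde g_t\circ\Phi_\varepsilon\circ g_t^{-1}$,
where $\widetilde g_t$ is the Loewner map of $\Phi_\varepsilon(\gamma[0,t])$.
After reflection, $H_t$ has dilatation $O(\varepsilon)$, supported in the
disks of radius $y_t(z_0)/5$ about $g_t(z_0)$ and its conjugate. Factor
it into two maps, each with dilatation in one disk. The area theorem
for quasiconformal extensions \cite{AIM} gives
\[
 |H_t''(W_t)/H_t'(W_t)|\leq C|\varepsilon|\,y_t(z_0)^2/|Z_t(z_0)|^3 .
\]
The image curve has driving value $H_t(W_t)$ and capacity clock
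$\int H_t'(W_t)^2dt$, and
\[
 d[H_t(W_t)]=H_t'(W_t)\,dW_t+(\kappa/2-3)H_t''(W_t)\,dt
\]
by \cite[Section 5]{LSW}. By \eqref{eq:loewner}, the squared
Cameron--Martin norm of the drift up to $\varsigma$, in the new clock,
is at most $C\varepsilon^2$.

Suppose that $G\in\Ccyl$ vanishes whenever
$\dist(z_0,\gamma)\leq100\varrho$. Girsanov's theorem gives
$|\E G(\Phi_\varepsilon\gamma)-\E G(\gamma)|\leq C|\varepsilon|\|G\|_2$ for
small $\varepsilon$. Consequently
\[
 \Bigl|\E\Rea\int q_G\mu\,dA\Bigr|\leq C\|G\|_2 .
\]
Now let $F_j\to0$ in $L^2$ and $q_{F_j}\to q$ in the energy norm. Apply
the last bound to $F_jG$ and use the product rule. It follows that
$\E[G\Rea\int q\mu\,dA]=0$. Varying $G$ shows that
$\Rea\int q\mu\,dA=0$ almost surely on $\{\dist(z_0,\gamma)>101\varrho\}$.
A countable dense family of $z_0,\varrho,\mu$ gives $q=0$. Thus $\cE$ is
closable.\qed

\end{document}
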